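\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{const}[prop]{Construction}

\newcommand{\acl}{\mathrm{acl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\hull}[1]{\langle #1\rangle}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\title{Linear Zarankiewicz bounds and one-basedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theories whose definable bipartite graphs satisfy linear Zarankiewicz bounds are characterized: they are those in which every definable relation is a Boolean combination of relations $f(x)=g(y)$, for functions $f$ and $g$ which need not be definable. It is then shown that such a theory, even an $\omega$-stable one, need not have a one-based expansion. This answers a question of Chernikov and Starchenko.
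\end{abstract}
\maketitle

\section*{Introduction}
One-based stable theories were characterized by Hrushovski and Pillay \cite{HP} as those in which every definable set is a Boolean combination of weakly normal ones. This has consequences for counting. In a one-based theory, a finite induced subgraph of a definable bipartite graph which contains no $K_{k,k}$ has only linearly many edges (see \cite{Ev,CS}), in contrast with the incidences between points and lines over a field. The latter property is called \emph{linear Zarankiewicz}. Unlike one-basedness, it passes to reducts.

Evans \cite{Ev} discovered that the uncollapsed version of Hrushovski's construction \cite{Hr}, although not one-based, is a reduct of a one-based structure. So it satisfies linear Zarankiewicz as well. In their study of the combinatorics of one-based structures, Chernikov and Starchenko ask whether this is always the explanation: \emph{Does every stable theory satisfying linear Zarankiewicz admit a one-based expansion?} \cite[Problem 6.8]{CS}. There are two issues here. The first is combinatorial: can the definable relations be decomposed into weakly normal relations at all? The second is model-theoretic: can the pieces be chosen so that the structure they generate is one-based? We shall see that the first answer is always yes, and that the second may be no.

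In Section 1 we discuss equality-based relations, which are known from communication complexity \cite{HHH,HWZ}, and give a criterion for recognizing them. In Section 2 we prove that a relation is equality-based if and only if all relations derived from it by Boolean operations satisfy linear Zarankiewicz (Theorem \ref{relations}). The forward implication, and the converse for relations which are themselves $K_{k,k}$-free, were known \cite{Ev,EHK,CS}. Theorem \ref{theories} is the resulting characterization for theories; it shows in particular that linear Zarankiewicz implies the strong Erd\H os--Hajnal property.

In Section 3 we construct an $\omega$-stable theory satisfying linear Zarankiewicz which is not even interpretable in a one-based theory (Theorem \ref{counter}). So the problem has a negative answer. The construction combines Hrushovski's predimension and Evans' use of the marriage theorem with dense hypergraphs of large girth.

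Theories are complete and have infinite models, and one-based theories are understood to be stable. Variables may be finite tuples. For stability theory we refer to \cite{Pi}.

\section{Equality-based relations}
By a \emph{relation} we mean a subset $E$ of a product $X\times Y$ of two non-empty sets, viewed as a bipartite graph. We put $E_x=\{y:E(x,y)\}$ and $E^y=\{x:E(x,y)\}$. The relation is \emph{$K_{k,k}$-free} if it contains no product of two sets of size $k$.

\begin{defn}[Linear Zarankiewicz]
A relation $E\subseteq X\times Y$ satisfies \emph{linear Zarankiewicz} (LZ) if for every $k$ there is $c$ such that for all finite $A\subseteq X$ and $B\subseteq Y$, if $E\cap(A\times B)$ is $K_{k,k}$-free, then
\[|E\cap(A\times B)|\le c\,(|A|+|B|).\]
A theory satisfies LZ if every formula $\varphi(x,y)$ defines a relation satisfying LZ in some (equivalently, every) model.
\end{defn}

\begin{defn}[Equality-based, derived]
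Consider relations on $U\times V$.
\begin{enumerate}
\item An \emph{equality} is a relation $f(u)=g(v)$, where $f$ and $g$ are arbitrary functions on $U$ and $V$.
\item A \emph{pullback} of $E\subseteq X\times Y$ is a relation $E(f(u),g(v))$, where $f:U\to X$ and $g:V\to Y$ are arbitrary.
\item A relation is \emph{equality-based} if it is a finite Boolean combination of equalities.
\item A relation is \emph{derived from} $E$ if it is a finite Boolean combination of equalities and pullbacks of $E$.
\end{enumerate}
\end{defn}

Any condition on $u$ alone, or on $v$ alone, is an equality in which one function is constant. Recall that $E$ is \emph{weakly normal} if for some $k$ every $x$ lies in at most $k$ distinct sets $E^y$. Equalities are weakly normal. Conversely, a weakly normal relation is the union of $k$ equalities $f_i(x)=E^y$, where the $f_i(x)$ list the sets $E^y$ containing $x$, padded by a dummy value. So the equality-based relations are just the Boolean combinations of weakly normal ones.

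The next two lemmas are known (compare \cite{Ev,EHK,HHH,CS}); we include the short proofs.

\begin{lemma}\label{easy}
Let $E\subseteq X\times Y$ be a Boolean combination of $m$ equalities, and let $A\subseteq X$ and $B\subseteq Y$ be finite and non-empty.
\begin{enumerate}
\item If $E\cap(A\times B)$ is $K_{k,k}$-free, it has at most $8^mk\,(|A|+|B|)$ elements. So $E$ satisfies LZ.
\item There are $A'\subseteq A$ and $B'\subseteq B$ with $|A'||B'|\ge8^{-m}|A||B|$ such that $A'\times B'$ is contained in $E$ or disjoint from $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $E$ as a union of at most $2^m$ conjunctions of equalities and negated equalities, and fix one conjunction. Its positive part defines in $A\times B$ a union of blocks $A_w\times B_w$, with the $A_w$ pairwise disjoint and the $B_w$ pairwise disjoint. Let $f_i(x)\ne g_i(y)$, for $i\in I$, be its negative part. Colour the pairs $(i,z)$, where $z$ is a value of $f_i$ or $g_i$, red or blue independently at random. Keep those $x\in A_w$ for which all $(i,f_i(x))$ are red, and those $y\in B_w$ for which all $(i,g_i(y))$ are blue. The remaining vertices span a complete bipartite subgraph, which has at most $k(|A_w|+|B_w|)$ edges. Each edge of the conjunction in this block survives with probability at least $4^{-m}$. Now sum over the blocks and the conjunctions.

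(2) By iteration it suffices to treat one equality $f(x)=g(y)$. If it holds for at most half of the pairs, the same random colouring yields a product set of expected density at least $1/8$ on which it fails. Otherwise let $s_z$ and $t_z$ be the densities of $f^{-1}(z)$ in $A$ and of $g^{-1}(z)$ in $B$. Then $\sum s_zt_z>1/2$ and $\sum\sqrt{s_zt_z}\le1$, so $s_zt_z>1/4$ for some $z$.
\end{proof}

\begin{lemma}\label{orient}
Suppose $Z\subseteq U\times V$ is $K_{k,k}$-free and satisfies LZ. Then there are finitely many functions $f_i:U\to V$ and $g_i:V\to U$ such that $Z(u,v)$ implies $v=f_i(u)$ or $u=g_i(v)$ for some $i$.
\end{lemma}
\begin{proof}
Let $c$ be the constant for $k$. Every non-empty finite subgraph has a vertex of degree at most $2c$. Removing such vertices one by one, we can orient any finite subgraph with out-degrees at most $2c$. By compactness the whole graph has such an orientation. Let the functions list the out-neighbours.
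\end{proof}

\begin{lemma}\label{derived}
Suppose $T$ satisfies LZ and $E$ is definable in $M\models T$. Then every relation derived from $E$ satisfies LZ.
\end{lemma}
\begin{proof}
Let $Z\subseteq U\times V$ be a Boolean combination of relations $E(f_i(u),g_i(v))$ and $f'_j(u)=g'_j(v)$. Let $\psi(\bar x\bar zz_0,\bar y\bar ww_0)$ be the same combination of the formulas $E(x_i,y_i)$ and $z_j=w_j$, where $z_0,w_0$ are dummy variables; any parameters can be absorbed into one side. Given finite $A\subseteq U$ and $B\subseteq V$, identify $A\cup B$ together with the values of the $f'_j$ on $A$ and of the $g'_j$ on $B$ with a subset of $M$. The injections $u\mapsto(\bar f(u),\bar f'(u),u)$ and $v\mapsto(\bar g(v),\bar g'(v),v)$ identify $Z\cap(A\times B)$ with an induced subgraph of $\psi$. So the constants for $\psi$ work for $Z$.
\end{proof}

A relation $E$ is \emph{stable} if for some $n$ there are no $x_i,y_j$ $(i,j<n)$ with $E(x_i,y_j)\Leftrightarrow i<j$.

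\begin{lemma}\label{stable}
If all relations derived from $E$ satisfy LZ, then $E$ is stable.
\end{lemma}
\begin{proof}
By \cite{BCSTT} there are finite $K_{2,2}$-free incidence graphs between points and axis-parallel rectangles in $\mathbb R^2$ of arbitrarily large average degree. Incidence is a conjunction of four inequalities. If $E$ is unstable, each of these graphs is thus an intersection of four pullbacks of $E$. With one further equality we see that their disjoint union is derived from $E$. But it does not satisfy LZ.
\end{proof}

In order to find equalities we shall use compactness in a language which names all functions. Let $\Omega$ be an infinite set, equipped with all finitary relations and functions. Put $\lambda=(2^{|\Omega|})^+$, and let $\Omega^*$ be a $\lambda^+$-saturated and strongly $\lambda^+$-homogeneous elementary extension. For $X\subseteq\Omega$ we write $X^*$ for its interpretation in $\Omega^*$. For other relations and for functions we omit the star.

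\begin{defn}[Hull]
The \emph{hull} of $a\in\Omega^*$ is $\hull a=\{f(a)\mid f:\Omega\to\Omega\}$. We write $(a,b)\sim(a',b')$ if for all $f,g:\Omega\to\Omega$
\[f(a)=g(b)\Leftrightarrow f(a')=g(b').\]
\end{defn}

A hull contains $\Omega$, has size less than $\lambda$, and is closed under all functions of the language. As these include Skolem functions, hulls and their intersections are elementary substructures of $\Omega^*$. If $b\in\hull a$, then $\hull b\subseteq\hull a$.

\begin{lemma}\label{criterion}
\begin{enumerate}
\item If $(a,b)\sim(a',b')$, then $f(a)\mapsto f(a')$ and $g(b)\mapsto g(b')$ define a bijection $\gamma:\hull a\cup\hull b\to\hull{a'}\cup\hull{b'}$. It fixes $\Omega$ and restricts to isomorphisms $\hull a\to\hull{a'}$ and $\hull b\to\hull{b'}$.
\item Let $X,Y\subseteq\Omega$ and $E\subseteq X\times Y$. If $E(a,b)\Leftrightarrow E(a',b')$ whenever $(a,b)\sim(a',b')$ in $X^*\times Y^*$, then $E$ is equality-based.
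\end{enumerate}
\end{lemma}
\begin{proof}
(1) Taking $g$ constant, we see that $a$ and $a'$ satisfy the same unary predicates, so they have the same type. The same holds for $b$ and $b'$. This gives the two isomorphisms, and the definition of $\sim$ says that their union is well defined and injective.

(2) By saturation and compactness, a formula whose truth value is determined by those of the formulas $f(x)=g(y)$ is equivalent to a finite Boolean combination of them.
\end{proof}

\section{Linear bounds and canonical parameters}
We now turn to the converse of Lemma \ref{easy}. We need some local stability theory, which is valid for a stable formula in an arbitrary theory; see \cite[Chapter 1, Sections 2 and 3]{Pi} and \cite[Chapter II]{Sh}.

\begin{fact}\label{local}
Let $E(x,y)$ be a stable formula.
\begin{enumerate}
\item There is $r\ge1$ such that for every model $N$ and every $a$ in an elementary extension, the trace of $E_a$ on $N$ is that of a Boolean combination of $r$ sets $E_x$ with $x\in N$.
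\item The space of complete $E$-types over a model has finite Cantor--Bendixson rank.
\item If $(a_i)_i$ is an infinite indiscernible sequence, then $\{i:E(a_i,b)\}$ is finite or cofinite for every $b$.
\end{enumerate}
Moreover, Boolean combinations of stable formulas are stable.
\end{fact}

Fix a stable relation $E\subseteq X\times Y$, and take $r$ as in Fact \ref{local}. Let $D$ be the set of all subsets of $Y$ which are Boolean combinations of $r$ sets $E_x$. Choose functions $x_1,\dots,x_r:D\to X$ such that each $u\in D$ is a Boolean combination of the $E_{x_i(u)}$. There are only finitely many Boolean functions of $r$ arguments, and the choice of one is a condition on $u$ alone. Hence
\begin{equation}\label{member}
\text{the relation $y\in u$ on $D\times Y$ is derived from $E$, and is stable.}
\end{equation}

Take $\Omega$ containing $X$, $Y$ and $D$, and identify each element of $D^*$ with the subset of $Y^*$ it defines. Let $\mathcal S$ be the closure of $\{E_a:a\in X^*\}$ in the product space $2^{Y^*}$. This is the space of complete $E$-types over $\Omega^*$, and $\mathcal S\subseteq D^*$ by Fact \ref{local}(1). Thus a type is identified with its canonical parameter. We write $\rk$ for Cantor--Bendixson rank in $\mathcal S$. It is finite and invariant under automorphisms of $\Omega^*$.

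\begin{defn}
For $p,q\in\mathcal S$ we write $p\lhd q$ if $p\cap\hull q=q\cap\hull q$.
\end{defn}

In other words, $q$ is the non-forking extension of the restriction of $p$ to $\hull q$. We shall use repeatedly that two elements of $D^*$ which lie in an elementary substructure, and have the same trace on it, are equal.

\begin{lemma}\label{rank}
If $p\lhd q$ and $p\ne q$, then $\rk(p)<\rk(q)$.
\end{lemma}
\begin{proof}
The set $\{u\in\mathcal S:u\lhd q\}$ is closed and invariant under automorphisms fixing $q$. It has finitely many elements of maximal rank. These are algebraic over $q$, so they lie in $\hull q$. As they have the same trace on $\hull q$ as $q$, they are equal to $q$.
\end{proof}

The following proposition is the main step. It is a form of one-basedness, with hulls in place of algebraic closure.

\begin{prop}\label{key}
Suppose all relations derived from $E$ satisfy LZ. If $p\lhd q$, then $q\in\hull p$.
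\end{prop}
\begin{proof}
Otherwise choose $p\lhd q$ with $q\notin\hull p$ and $\rk(q)-\rk(p)$ minimal. Consider the following conditions on $(u,v)\in D\times D$:
\begin{itemize}
\item[(a)] $u\in A$ and $v\in B$, for $A,B\subseteq D$ with $p\in A^*$ and $q\in B^*$;
\item[(b)] $g(v)\in u\Leftrightarrow g(v)\in v$, for $g:D\to Y$;
\item[(c)] $f(u)\ne v$, for $f:D\to D$.
\end{itemize}
Each is derived from $E$; for (b) this follows from (\ref{member}). Interpreted in $\Omega^*$, together they say that $u$ has the type of $p$, that $v$ has the type of $q$, that $u\lhd v$, and that $v\notin\hull u$. In particular they hold of $(p,q)$.

Suppose a finite conjunction of these conditions is $K_{k,k}$-free for some $k$. Then Lemma \ref{orient} yields $q\in\hull p$ or $p\in\hull q$. In the second case $p$ and $q$ lie in $\hull q$ and have the same trace on it, so $p=q$. Both cases contradict $q\notin\hull p$.

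Hence every finite conjunction contains arbitrarily large complete bipartite graphs. By Ramsey's theorem and compactness there are $q_0\ne q_1$ and an indiscernible sequence $(p_i:i<\lambda)$ of distinct elements such that every pair $(p_i,q_j)$ satisfies all the conditions. The $p_i$ are conjugate to $p$ and the $q_j$ to $q$, so they lie in $\mathcal S$ and have rank $\rk(p)$ and $\rk(q)$, respectively.

By (\ref{member}) and Fact \ref{local}(3), every $y\in Y^*$ lies in finitely many or in cofinitely many $p_i$. Put
\[u=\{y\in Y^*:y\in p_i\text{ for cofinitely many }i\}.\]
Every neighbourhood of $u$ contains cofinitely many $p_i$. So $u\in\mathcal S$ and $\rk(u)>\rk(p)$. Choose $j$ with $u\ne q_j$. All $p_i$ agree with $q_j$ on $\hull{q_j}$, whence $u\lhd q_j$, and $\rk(u)<\rk(q)$ by Lemma \ref{rank}. Finally, at each $y\in Y^*\cap\hull u$ only finitely many $p_i$ differ from $u$. As $|\hull u|<\lambda$, there is $i$ with $p_i\lhd u$. Thus
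\[p_i\lhd u\lhd q_j\qquad\text{and}\qquad\rk(p)<\rk(u)<\rk(q).\]
By minimality $u\in\hull{p_i}$ and $q_j\in\hull u$. So $q_j\in\hull{p_i}$, contradicting (c).
\end{proof}

\begin{theorem}\label{relations}
A relation $E$ is equality-based if and only if every relation derived from $E$ satisfies LZ.
\end{theorem}
\begin{proof}
$(\Rightarrow)$ A relation derived from an equality-based one is again equality-based, so Lemma \ref{easy} applies.

$(\Leftarrow)$ By Lemma \ref{stable} the relation $E$ is stable, and we can use the notation above. Let $(a,b)\in X^*\times Y^*$. By Fact \ref{local}(1) there is $q\in D^*\cap\hull b$ with the same trace on $\hull b$ as $E_a$. For every $n$, the statement
\[\forall y_1,\dots,y_n\in Y\ \exists x\in X\ \bigwedge_{i\le n}\big(E(x,y_i)\leftrightarrow y_i\in q\big)\]
holds in $\hull b$, and hence in $\Omega^*$. So $q\in\mathcal S$. As $\hull q\subseteq\hull b$ we have $E_a\lhd q$, and Proposition \ref{key} gives $q\in\hull{E_a}\subseteq\hull a$. Thus $q$ lies in $C=\hull a\cap\hull b$.

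Now suppose $(a,b)\sim(a',b')$. Define $q'$ and $C'$ in the same way, and take $\gamma$ as in Lemma \ref{criterion}(1). Then $\gamma(C)=C'$. Since $\gamma$ is an isomorphism on $\hull a$, the element $\gamma(q)\in C'$ has the same trace on $C'$ as $E_{a'}$, and hence as $q'$. Therefore $\gamma(q)=q'$. Since $\gamma$ is also an isomorphism on $\hull b$,
\[E(a,b)\Leftrightarrow b\in q\Leftrightarrow b'\in q'\Leftrightarrow E(a',b').\]
We conclude by Lemma \ref{criterion}(2).
\end{proof}

\begin{theorem}\label{theories}
For a theory $T$ the following conditions are equivalent:
\begin{enumerate}
\item $T$ satisfies linear Zarankiewicz.
\item Every relation definable in a model of $T$ is equality-based.
\item Every model of $T$ has an expansion in which each formula $\varphi(x,y)$ of the original language is a Boolean combination of weakly normal formulas.
\end{enumerate}
\end{theorem}
\begin{proof}
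Lemma \ref{derived} and Theorem \ref{relations} give $(1)\Rightarrow(2)$, and Lemma \ref{easy} gives the converse. Conditions (2) and (3) are equivalent since the equality-based relations are the Boolean combinations of weakly normal ones.
\end{proof}

\begin{cor}
Suppose $T$ satisfies LZ. Then for each formula the constant $c$ can be taken linear in $k$. Moreover, $T$ has the strong Erd\H os--Hajnal property: for every definable relation $E$ there is $\varepsilon>0$ such that any finite $A$, $B$ have subsets $A'$, $B'$ of relative size at least $\varepsilon$ with $A'\times B'$ contained in $E$ or disjoint from $E$.
\end{cor}
\begin{proof}
Combine Theorem \ref{theories} and Lemma \ref{easy}.
\end{proof}

\begin{example}
The order on $\mathbb Q$ satisfies LZ: if it is $K_{k,k}$-free on $A\times B$, then every edge meets the $k$ least elements of $A$ or the $k$ greatest elements of $B$. But it is unstable, and hence not equality-based. So the derived relations cannot be omitted from Theorem \ref{relations}.
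\end{example}

\section{A theory without one-based expansions}
Condition (3) of Theorem \ref{theories} says nothing about the new formulas of the expansion. We shall now see that these cannot be controlled in general.

A \emph{hypergraph} is a set with a family of three-element subsets, called edges, regarded as a structure with one ternary relation. Subsets carry the induced structure. The \emph{incidence graph} joins each edge to its three vertices.

For every $n\ge2$ fix a finite non-empty hypergraph $H_n$ with at least $n|H_n|$ edges whose incidence graph has no cycle of length at most $2n$. It exists by the usual deletion argument. On $m$ vertices, choose each triple independently with probability $12n/m^2$. The expected number of edges is $(2+o(1))nm$, and the expected number of cycles of length $2\ell$ is at most $(12n)^\ell$. For large $m$ it suffices to delete an edge from each short cycle. Let $H$ be the disjoint union of the $H_n$. Note that two vertices lie in at most one edge of $H$.

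\begin{defn}[Strong subset]
Let $A\subseteq B$ be hypergraphs. For finite $S\subseteq B\setminus A$ let $e(S/A)$ be the number of edges contained in $A\cup S$ which meet $S$. We say that $A$ is \emph{strong} in $B$, written $A\le B$, if $e(S/A)\le|S|$ for all such $S$.
\end{defn}

This is the notion of \cite{Hr}, except that we impose no bound on the edges within $A$. It has the usual properties.

\begin{lemma}\label{strong}
\begin{enumerate}
\item If $A\le B\le C$, then $A\le C$. The union of a chain of strong subsets is strong.
\item If $A\le B$, every finite subset of $B$ is contained in some $A'\le B$ with $A\subseteq A'$ and $A'\setminus A$ finite.
\item If every edge of $B\cup C$ lies in $B$ or in $C$, and $B\cap C\le C$, then $B\le B\cup C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $e(S/A)\le e(S\cap B/A)+e(S\setminus B/B)$. For chains, note that a failure of strength is witnessed by finitely many edges.

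(2) Among the finite $S\subseteq B\setminus A$ such that $A\cup S$ contains the given set, choose one with $|S|-e(S/A)$ minimal, and put $A'=A\cup S$.

(3) For $S\subseteq C\setminus B$ we have $e(S/B)=e(S/B\cap C)$.
\end{proof}

\begin{const}
Let $P\le Q$ be finite hypergraphs, and let $\iota$ be an injection of the set $P$ into a hypergraph $A$. We obtain $A\oplus_\iota Q$ from $A$ by adding a new copy of $Q\setminus P$, together with the edges of $Q$ which meet $Q\setminus P$, attached via $\iota$. Clearly $A\le A\oplus_\iota Q$.

By bookkeeping there is a chain $H=A_0\le A_1\le\cdots$ of extensions of this form, with countable union $M$, such that:
\begin{itemize}
\item[$(*)$] For all finite $P\le Q$ and every injection $\iota:P\to M$ there is $i$ with $\iota(P)\subseteq A_i$ and $A_{i+1}=A_i\oplus_\iota Q$.
\end{itemize}
All $A_i$ are strong in $M$. Put $T=\mathrm{Th}(M)$.
\end{const}

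We apply the notation of Section 1 with $\Omega=\bigcup_{n\ge1}M^n$. Thus $M^*$ is an $\aleph_1$-saturated model of $T$, and $H\subseteq H^*\subseteq M^*$.

\begin{lemma}\label{union}
Let $a,b\in\Omega^*$ and $N=(\hull a\cup\hull b)\cap M^*$. Then every edge contained in $N$ is contained in $\hull a$ or in $\hull b$, and $N\le M^*$. In particular $H\le M\le M^*$.
\end{lemma}
\begin{proof}
We first consider the edges not contained in $H^*$, following \cite{Ev}. As $H\le M$, any $m$ edges of $M$ not contained in $H$ cover at least $m$ vertices of $M\setminus H$. By the marriage theorem for families of finite sets, these edges have distinct representatives in $M\setminus H$. So there are functions $\pi_1,\pi_2:M\to M$ such that every edge not contained in $H$ has the form
\[\{v,\pi_1(v),\pi_2(v)\}\quad\text{with }v\notin H.\]
The same holds for $M^*$ and $H^*$. If $v$ lies in a hull, then so does the whole edge. Hence such an edge, if contained in $N$, lies in $\hull a$ or in $\hull b$. Moreover, for finite $S\subseteq M^*\setminus N$, any such edge counted by $e(S/N)$ has $v\in S\setminus H^*$. So these edges contribute at most $|S\setminus H^*|$ to $e(S/N)$.

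Now consider the edges contained in $H^*$. If such an edge lies in $N$, two of its vertices lie in the same hull. They determine the third, which therefore lies in that hull too. This proves the first assertion. It remains to show that the edges of $H^*$ contribute at most $|S\cap H^*|$ to $e(S/N)$.

Each $H_n$ is finite and is a union of components of $H$, so no edge of $H^*$ meets both $H$ and $H^*\setminus H$. The cycles of a given length in the incidence graph of $H$ lie in finitely many $H_n$. Hence the incidence graph of $H^*\setminus H$ is a forest. As $H\subseteq N$, all the edges we have to count belong to this forest.

Let $\Gamma$ be one of its components. Let $\Gamma_a$ be the subgraph formed by the vertices in $\hull a$ and the edges contained in $\hull a$, and define $\Gamma_b$ similarly. If two vertices of $\Gamma$ lie in $\hull a$, then by elementarity they are joined by a path in $\Gamma_a$. So $\Gamma_a$ is connected or empty, and so is $\Gamma_b$. Contract each component of $\Gamma_a\cup\Gamma_b$ to a point. We obtain a tree with at most two contracted points.

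Consider $m>0$ edges of $H^*$ in $\Gamma$ which are counted by $e(S/N)$, and put $s=|S\cap\Gamma|$, so $s\ge1$. None of these edges has been contracted. Each has three neighbours in the new tree, all of them in $S\cap\Gamma$ or contracted points. We thus have a forest with at most $m+s+2$ nodes and $3m$ incidences. Hence $3m\le m+s+1$, and
\[m\le\frac{s+1}2\le s.\]
Summing over $\Gamma$ gives $N\le M^*$. For the last assertion take $a,b\in\Omega$.
\end{proof}

\begin{lemma}\label{extension}
Suppose $H\subseteq A\le M^*$ with $A\setminus H$ finite, and let $B$ be a hypergraph with $A\le B$ and $B\setminus A$ finite. Then $B$ embeds into $M^*$ over $A$ with strong image.
\end{lemma}
\begin{proof}
Only finitely many edges of $B$ meet $B\setminus A$. Choose a finite $P\subseteq A$ containing $A\setminus H$ and all vertices in $A$ of these edges, and put $Q=P\cup(B\setminus A)$. Then $P\le Q$.

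For each injection $\iota:P\to M$, condition $(*)$ provides a set $C_\iota\supseteq H\cup\iota(P)$ and a copy of $Q\setminus P$, which together form a strong subset of $M$ isomorphic to $C_\iota\oplus_\iota Q$. Regard $\iota$ as a tuple. The relation $z\in C_\iota$ and the functions giving the copy belong to the language of $\Omega$, and the properties just listed are expressed by a set of first-order sentences. So they hold in $\Omega^*$, and we may take for $\iota$ the inclusion of $P$ in $M^*$.

We obtain $C\supseteq H^*\cup P\supseteq A$ with $C\oplus_\iota Q\le M^*$. Its subset $A\oplus_\iota Q$ is isomorphic to $B$ over $A$. Since $A\le C$, Lemma \ref{strong}(3) yields $A\oplus_\iota Q\le C\oplus_\iota Q\le M^*$.
\end{proof}

\begin{cor}\label{types}
An isomorphism between strong subsets of $M^*$ containing $H$ which fixes $H$ pointwise is an elementary map of the hypergraph $M^*$.
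\end{cor}
\begin{proof}
By Lemmas \ref{strong}(2) and \ref{extension}, those isomorphisms whose domain is finite over $H$ form a back-and-forth system, so they are elementary. Let $\gamma:N\to N'$ be an arbitrary one. Any finite subset of $N$ lies in some $A\le N$ containing $H$ and finite over $H$. Then $A\le M^*$ and $\gamma(A)\le N'\le M^*$, so $\gamma$ is elementary on $A$.
\end{proof}

\begin{prop}\label{tame}
$T$ is $\omega$-stable and satisfies LZ.
\end{prop}
\begin{proof}
By Lemma \ref{strong}, every countable subset of $M^*$ lies in a countable $N\le M^*$ containing $H$, and every $a\in M^*$ lies in a strong set $N\cup S$ with $S$ finite and disjoint from $N$. As $e(S/N)$ is finite, there are only countably many possibilities for $(N\cup S,a)$ up to isomorphism over $N$. By Corollary \ref{types} there are countably many types over $N$, and $T$ is $\omega$-stable.

Let $\varphi(x,y)$ be a formula, and let $(a,b)\sim(a',b')$ be pairs of tuples from $M^*$ of the appropriate lengths. Take $\gamma$ as in Lemma \ref{criterion}(1). By Lemma \ref{union}, the restriction of $\gamma$ to $M^*$ is an isomorphism between two strong subsets. It fixes $H$ and sends the coordinates of $a,b$ to those of $a',b'$. So $\varphi(a,b)\Leftrightarrow\varphi(a',b')$ by Corollary \ref{types}. By Lemma \ref{criterion}(2) the relation defined by $\varphi$ in $M$ is equality-based, and by Lemma \ref{easy} it satisfies LZ.
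\end{proof}

Recall that a stable theory is one-based if $A\ind_{\acl(A)\cap\acl(B)}B$ for all sets $A$ and $B$, where algebraic closure includes imaginaries. This is preserved by naming parameters. The next proof uses the first step of the classical construction of a group in a non-trivial one-based theory (see \cite[Chapter 5]{Pi}), although the group itself is not needed.

\begin{prop}\label{noexp}
No model of $T$ is interpretable in a model of a one-based theory.
\end{prop}
\begin{proof}
Suppose otherwise, and work in a monster model of the one-based theory, with imaginaries. The interpreted hypergraph $V$ is a sufficiently saturated model of $T$, so we may assume $M\preceq V$. Name the elements of $M$ and the parameters of the interpretation. The hypergraph type over $M$ of any finite tuple from $V$ is realized in $M^*$, and $M\le M^*$. Therefore
\begin{equation}\label{sparse}
\text{every finite $S\subseteq V\setminus M$ contains at most $|S|$ edges.}
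\end{equation}
From now on, types, algebraic closure and independence refer to the one-based theory.

We claim that there is an edge none of whose vertices is algebraic over another. If not, compactness gives a formula $\theta(x,y)$ and a number $d$ such that $\theta$ has at most $d$ solutions $y$ for each $x$, and every edge contains distinct $x,y$ with $\theta(x,y)$. Since two vertices lie in at most one edge of $H_n$, this hypergraph has at most $d|H_n|$ edges. For $n>d$ this is false.

Let $\{a,b,c\}$ be such an edge. Its vertices are not in $\acl(\emptyset)$, so none of their conjugates lies in $M$. Take $a'c'\equiv_{\acl(b)}ac$ with $a'c'\ind_bac$. Then $\{a',b,c'\}$ is an edge, and $a,a',c,c'$ are distinct, as none of them is algebraic over $b$.

Put $I=\acl(b)\cap\acl(c)$. One-basedness gives $c\ind_Ib$, and so $c'\ind_Ib$. By transitivity $c'\ind_Iabc$, whence $c'\ind_ca$. As $a\notin\acl(c)$, we get $a\notin\acl(cc')$. By symmetry $a'\notin\acl(cc')$ and $c,c'\notin\acl(aa')$. So
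\[G=\acl(aa')\cap\acl(cc')\]
contains none of $a,a',c,c'$. By one-basedness again, $aa'\ind_Gcc'$.

Choose a $G$-independent family consisting of five realizations $a_ia'_i$ of $\tp(aa'/G)$ and five realizations $c_jc'_j$ of $\tp(cc'/G)$. No coordinate lies in $G=\acl(G)$, so the coordinates form a set $W$ of $20$ distinct points. Types over $G$ are stationary, so $a_ia'_ic_jc'_j\equiv_Gaa'cc'$ for all $i,j$. Hence there are conjugates $b_{ij}$ of $b$ such that
\[\{a_i,b_{ij},c_j\}\qquad\text{and}\qquad\{a'_i,b_{ij},c'_j\}\]
are edges. Let $S\subseteq V\setminus M$ consist of $W$ and the $b_{ij}$, and let $t$ be the number of pairs $(i,j)$ with $b_{ij}\notin W$. Then $|S|\le20+t$.

These $t$ pairs give $2t$ edges not contained in $W$, which are distinct because their intersections with $W$ are. The other values of $(i,j)$ give $2(25-t)$ sets $\{a_i,c_j\}$ and $\{a'_i,c'_j\}$, each contained in an edge inside $W$. A triple contains at most two such sets, so there are at least $25-t$ edges inside $W$. Thus $S$ contains at least $25+t$ edges, contradicting (\ref{sparse}).
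\end{proof}

\begin{theorem}\label{counter}
There is an $\omega$-stable theory in a language with one ternary relation which satisfies linear Zarankiewicz and is not interpretable in any one-based theory. In particular it has no one-based expansion, even if new sorts are allowed.
\end{theorem}
\begin{proof}
Combine Propositions \ref{tame} and \ref{noexp}.
\end{proof}

\section{Further remarks}
Theorem \ref{relations} applies to a class of finite bipartite graphs, by taking their disjoint union. In the language of communication complexity, it says that there is only one obstruction to a protocol using a bounded number of equality queries: with boundedly many queries to the given problem and to equality, one can compute $K_{k,k}$-free graphs of unbounded average degree for some fixed $k$. Our proof uses compactness and gives no explicit bounds.

For instance, boundedness of the factorization norm $\gamma_2$ passes to derived relations, and it implies LZ by a theorem of Balla, Hambardzumyan and Tomon \cite{BHT}. So Boolean matrices of bounded $\gamma_2$-norm are Boolean combinations of boundedly many equalities, as conjectured in \cite{HHH}. We recall a proof of this conjecture having been announced in 2026, and claim no priority for this consequence.

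The functions provided by Theorem \ref{theories} are defined on tuples. In our example, two vertices of an edge of $H$ select the third. This is harmless for $T$, which cannot see which pairs make a selection, as every pair lies in infinitely many edges. It seems plausible that a collapse of the construction gives a strongly minimal counterexample, but we have not proved this.

\end{document}
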